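\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CstarU}{\mathrm{C}^*_\mathrm{u}}
\newcommand{\Bp}{B^p_\mathrm{u}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\title[Bounded approximation for uniform Roe algebras]
{The bounded approximation property for uniform Roe algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

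\begin{abstract}
Sako characterized property A of a metric space $X$ with bounded geometry by exactness, and by local reflexivity, of the uniform Roe algebra $\CstarU(X)$. We prove that property A is already detected by the Banach space $\CstarU(X)$: it is equivalent to the bounded approximation property. The same holds on $\ell_p$ for every $1<p<\infty$. Boundedness cannot be dropped. We construct an expander whose uniform Roe algebra has Grothendieck's approximation property, the operator approximation property, and the weak expectation property. We also characterize property A by the local lifting property and by exactness of a single short sequence.
\end{abstract}

\maketitle

\section{Introduction}

Amenability of a geometric object can often be recognized by approximating an associated algebra with finite-dimensional ones. For metric spaces with bounded geometry, the relevant form of amenability is Yu's property A \cite{Yu}, and the algebra is the uniform Roe algebra $\CstarU(X)$. Skandalis, Tu and Yu showed that property A is equivalent to nuclearity of $\CstarU(X)$ \cite[Theorem 5.3]{STY}. Sako showed that nuclearity can be weakened to exactness, and even to local reflexivity \cite[Theorem 1.1]{Sako}.

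These conditions all involve matrix norms. Our aim is to remove the matrix norms, and to find how far the approximation can be weakened. We write $\Bp(X)$ for the uniform Roe algebra on $\ell_p(X)$. A linear map is called \emph{boundedly approximable} if it is a point-norm limit of a bounded net of finite rank maps.

\begin{theorem}\label{main}
Let $X$ be a metric space with bounded geometry, let $\A=\CstarU(X)$, and let $K$ be the ideal of compact operators in $\A$. The following are equivalent.
\begin{enumerate}
\item\label{m:A} $X$ has property A.
\item\label{m:BAP} The Banach space $\A$ has the bounded approximation property.
\item\label{m:MAP} For every $1<p<\infty$, $\Bp(X)$ has the metric approximation property.
\item\label{m:incl} For some $1<p<\infty$, the inclusion $\Bp(X)\to\B(\ell_p(X))$ is boundedly approximable.
\item\label{m:seq} The sequence $0\to K\otimes_{\min}\A\to\A\otimes_{\min}\A\to(\A/K)\otimes_{\min}\A\to0$ is exact.
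\item\label{m:norm} The algebraic tensor product $\A\odot\A$ has only one C$^*$-norm.
\item\label{m:LLP} $\A$ has the local lifting property.
\item\label{m:sep} The finite-dimensional subspaces of $\A$ embed into one separable operator space with uniformly bounded complete distortion.
\end{enumerate}
\end{theorem}

Exactness of $\A$ implies (\ref{m:incl}) for $p=2$, and local reflexivity implies (\ref{m:seq}). So the theorem contains Sako's implications. It also shows that property A depends only on the isomorphism class of the Banach space $\CstarU(X)$. For a countable group $G$, it says that $G$ is exact if and only if $\ell_\infty(G)\rtimes_{\mathrm{red}}G$ has the bounded approximation property.

It is natural to ask whether Grothendieck's approximation property, with no bound on the norms, is enough. It is not.

\begin{theorem}\label{example}
For every $D\ge3$, there is a sequence of $D$-regular expander graphs whose disjoint union $X$ satisfies the following.
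\begin{enumerate}
\item The ghost ideal of $\CstarU(X)$ is generated by the averaging projection, and is of type I.
\item $\CstarU(X)$ has the weak expectation property.
\item $\CstarU(X)$ has the operator approximation property, and hence Grothendieck's approximation property.
\end{enumerate}
\end{theorem}

An expander does not have property A. Thus this C$^*$-algebra has the approximation property but not the bounded one. The first Banach space of this kind is due to Figiel and Johnson \cite{FJ}; we do not know of an earlier C$^*$-algebra. We leave open whether the space in (2) or (3) can be a non-exact group.

Several other characterizations of property A have been found. It is equivalent to compactness of all ghosts (Roe and Willett \cite{RW}), and to equality of the maximal and reduced uniform Roe algebras (Deng and Tian \cite{DT}; Fu, Li and Zhang \cite{FLZ}). The paper \cite{FLZ} also treats quasi-local algebras, gives a tensor norm criterion for exactness of groups, and shows that a group is exact if its full C$^*$-algebra has the local lifting property. Chung \cite{Chung} proved that property A implies $p$-nuclearity of $\Bp(X)$, which gives (\ref{m:A})$\Rightarrow$(\ref{m:MAP}), and that $B^1_\mathrm{u}(X)$ is always $1$-nuclear. Theorem \ref{main} supplies the converse for each $1<p<\infty$, and $p=1$ has to be excluded. Guo, Qian and Wang \cite{GQW} gave a criterion for the averaging projection to generate the ghost ideal, and classified the ideals in that case. Theorem \ref{example} provides such spaces.

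Section \ref{s:signs} finds, in any space without property A, signed partial translations that no finite-dimensional model can follow. The closest earlier argument is in \cite{FLZ}, where graphs of large girth and scalar signings are used. We need signs that work against matrix coefficients of every size. Section \ref{s:bap} builds a finite-dimensional model from a bounded finite rank map. Section \ref{s:random} treats random regular graphs, and Section \ref{s:main} completes the proofs.

\section{Preliminaries}

\subsection{Notations}
As in \cite{Sako}, distances may be infinite. Bounded geometry means that the balls $N(x;R)$ have cardinality bounded in terms of $R$. We denote by $E_R$ the space of bounded operators $a$ with $a_{xy}=0$ for $\dist(x,y)>R$. The norm closure of $\bigcup_RE_R$ in $\B(\ell_p(X))$ is $\Bp(X)$, and $\CstarU(X)=B^2_\mathrm{u}(X)$. A \emph{ghost} is an element whose entries vanish at infinity. For a set $Y$, $P_Y$ is the coordinate projection. For a block matrix $a$ indexed by the vertices of a graph, $a_x$ and $a_e$ are its compressions to a vertex $x$ and to the two ends of an edge $e$.

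\subsection{Property A}
We use the definition of Higson and Roe \cite{HR}. The space $X$ has property A if for all $R,\epsilon>0$ there are $S>0$ and probability measures $\zeta_x$ on $N(x;S)$ such that $\|\zeta_x-\zeta_y\|_1\le\epsilon$ whenever $\dist(x,y)\le R$.

If $X$ does not have property A, then for some $R_0$ neither does the graph joining distinct points at distance at most $R_0$. Elek's theorem, applied to this graph, gives the following.

\begin{theorem}[{\cite[Theorem 1]{Elek}}]\label{elek}
If $X$ does not have property A, there are $R_0,D,\eta>0$ with the following property. For every $k_0$, there is a nonempty finite graph with vertices in $X$, degrees at most $D$, and edges of length at most $R_0$, in which at least $\eta|Y|$ edges leave every set $Y$ of at most $k_0$ vertices.
\end{theorem}

Such a graph has more than $k_0$ vertices.

\subsection{Approximation properties}
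A Banach space has the \emph{bounded approximation property} if its identity map is boundedly approximable, and the \emph{metric} one if the bound can be $1$. It has the \emph{approximation property} if the identity can be approximated by finite rank maps uniformly on compact sets.

Let $\K=\K(\ell_2)$. An operator space $\A$ has the \emph{operator approximation property} if for all $x\in\A\otimes_{\min}\K$ and $\epsilon>0$ there is a bounded finite rank map $T$ with $\|(T\otimes\id)x-x\|<\epsilon$. This implies the approximation property: a null sequence is a diagonal element of $\A\otimes_{\min}\K$, and every compact set lies in the closed convex hull of a null sequence.

A unital C$^*$-algebra $\A\subset\B(\mathcal H)$ has the \emph{weak expectation property} if the inclusion $\A\to\A^{**}$ extends to a unital completely positive map on $\B(\mathcal H)$. It has the \emph{local lifting property} if unital completely positive maps from $\A$ into quotient algebras have such lifts on every finite-dimensional operator subsystem. See \cite{BO} for these notions and the standard facts about nuclearity.

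\subsection{Operators on universal covers}\label{s:cover}
Let $G=(V,E)$ be a finite simple graph with degrees at most $D$. Let $Q$ be a self-adjoint operator on $\ell_2(V)\otimes\C^N$ whose block $Q_{xy}$ vanishes unless $x=y$ or $xy\in E$. It lifts to an operator $\widetilde Q$ on the universal cover of $G$, which is a forest. Suppose that
\begin{equation}\label{theta}
0<\theta\le\widetilde Q\le\theta^{-1}.
\end{equation}
The blocks of $Q$ then have norm at most $\theta^{-1}$, so $\|Q\|\le(D+1)/\theta$. Let $\Gamma_x$ and $\Gamma_e$ be the compressions of $\widetilde Q^{-1}$ to a lift of $x$ and of $e$. They lie between $\theta$ and $\theta^{-1}$.

For an edge $xy$ of the cover, let $T$ be the component containing $y$ after this edge is deleted, and put $S_{xy}=Q_{xy}[(\widetilde Q|_T)^{-1}]_{yy}Q_{yx}\ge0$. Here $|_T$ denotes compression. We regard $S_{xy}$ as a diagonal block at $x$. It depends only on the image of the oriented edge in $G$. For every subtree $C$ of the cover, the Schur complement formula gives
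\begin{equation}\label{schur}
(\widetilde Q^{-1}|_C)^{-1}=\widetilde Q|_C-\sum_{x\in C,\ y\notin C,\ y\sim x}S_{xy}.
\end{equation}
Taking for $C$ a vertex and an edge $e=xy$, we obtain
\begin{equation}\label{bethe}
Z_e:=\Gamma_e^{-1}-\Gamma_x^{-1}\oplus\Gamma_y^{-1}=\begin{pmatrix}S_{xy}&Q_{xy}\\Q_{yx}&S_{yx}\end{pmatrix},
\qquad Q=\sum_{x\in V}\Gamma_x^{-1}+\sum_{e\in E}Z_e.
\end{equation}

\begin{lemma}\label{local}
Let $f$ be continuous and $\epsilon>0$. If the girth of $G$ is large in terms of $f,\epsilon,D,\theta$, then the compressions of $f(Q)$ to vertices and edges are within $\epsilon$ of those of $f(\widetilde Q)$.
\end{lemma}

\begin{proof}
They are equal for a polynomial of degree less than the girth minus one. Approximate $f$ by polynomials on $[-(D+1)/\theta,(D+1)/\theta]$.
\end{proof}

\section{Signed partial translations}\label{s:signs}

\subsection{Graphs of large girth}
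Random sparsification of a non-amenable graph is a familiar device; see \cite{GL}, and \cite{FLZ} for the present setting. We need a nearly regular version. A family of partial injections $\sigma_i$ of a set \emph{has girth $g$} if the multigraph with an edge from $x$ to $\sigma_ix$, for each $i$ and each $x\in\dom\sigma_i$, has girth $g$ as an undirected graph. Loops and double edges count as cycles.

\begin{lemma}\label{girth}
Suppose that $X$ does not have property A. For $d\ge2$ and $\epsilon>0$, there is $R$ with the following property. For every $g$ and every finite $F\subset X$, there are a nonempty finite set $V\subset X\setminus F$ and partial injections $\sigma_1,\dots,\sigma_d$ of $V$ which move points by at most $R$, have girth greater than $g$, and satisfy $\sum_i|\dom\sigma_i|\ge(d-\epsilon)|V|$.
\end{lemma}

\begin{proof}
Take $R_0,D,\eta$ from Theorem \ref{elek} and put $\rho=1-\eta^2/4D^2$. Choose integers $m\ge d$ and $k\ge1$ with $d(2\sqrt m+2)/m\le\epsilon$ and $m\rho^k\le1/4$. Put $R=kR_0$.

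Given $g$ and $F$, take a graph as in Theorem \ref{elek} with $k_0\ge(D+1)^{kg}+2m|F|$. Let $V$ be its vertex set and $\Delta$ its Laplacian. The matrix $M=1-\Delta/2D$ is positive semidefinite and doubly stochastic. Cheeger's inequality gives $\|P_YMP_Y\|\le\rho$ for $|Y|\le k_0$. Taking balls for $Y$, we get $(M^j)_{xy}\le\rho^j$ for $j\le kg$.

Independently for all $(x,y)\in V^2$, draw an arrow $x\to y$ with probability $m(M^k)_{xy}$. The expected number of undirected cycles of length $j\le g$ is at most $(2m)^j\Tr M^{kj}\le2^{-j}|V|$. Delete one arrow from each such cycle. The original in-degrees and out-degrees have mean $m$ and variance at most $m$. Deleting at most $2\sqrt m|V|$ further arrows in expectation, we make them all at most $m$. Finally, delete the at most $2m|F|\le|V|$ arrows meeting $F$.

For some outcome, at least $(m-2\sqrt m-2)|V|$ arrows remain. By K\"onig's edge coloring theorem, they split into $m$ partial injections. Keep the $d$ largest, and replace $V$ by $V\setminus F$.
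\end{proof}

\subsection{Choice of signs}
For $c\colon E\to\{0,1,-1\}$, let $Q^c$ be obtained from $Q$ by multiplying the two off-diagonal blocks at each edge $e$ by $c(e)$. For scalar adjacency matrices, signings with small spectrum are studied in \cite{BL,MSS}. The next proof adapts the barrier method of Batson, Spielman and Srivastava \cite{BSS}.

\begin{proposition}\label{signing}
For all $D,N,\theta,\epsilon$, there is $g$ with the following property. If $G$ and $Q$ are as in Subsection \ref{s:cover} and $G$ has girth at least $g$, then $Q^c\ge-\theta$ for some $c\colon E\to\{0,1,-1\}$ with at most $\epsilon|V|$ zeros.
\end{proposition}

\begin{proof}
If $G$ is a forest, take $c=1$. Otherwise $n=|V|\ge g$. For any $c$, put
\[W_c=Q^c-\sum_{c(xy)=0}S_{xy}\oplus S_{yx}\ \le\ Q^c,\]
where the sum is over edges. Delete from the cover the lifts of the edges with $c=0$. By \eqref{schur}, $\widetilde W_c$ is conjugate, by a diagonal matrix of signs, to $\bigoplus_C(\widetilde Q^{-1}|_C)^{-1}$, where $C$ runs over the resulting components. So $W_c$ satisfies \eqref{theta}. The compression of $\widetilde W_c^{-1}$ to $x$ is $\Gamma_x$, and its compression to an edge $e=xy$ with $c(e)=0$ is $\Gamma_e^0=\Gamma_x\oplus\Gamma_y$.

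Let $\Gamma_e^\pm$ be $\Gamma_e$ with its off-diagonal blocks multiplied by $\pm1$. By \eqref{bethe}, changing $c(e)$ from $0$ to $\pm1$ adds $Z^\pm=(\Gamma_e^\pm)^{-1}-(\Gamma_e^0)^{-1}$ to $W_c$.

Call $(c,\delta)$ \emph{admissible} if $W_c+\delta$ is positive definite and
\[\Tr(W_c+\delta)^{-1}\le\sum_x\Tr\Gamma_x.\]
Since $W_0=\bigoplus_x\Gamma_x^{-1}$, the pair $(0,\delta)$ is admissible for every $\delta\ge0$. Below, the constants $C,C_1,C_2,C_3$ and $\delta_1\in(0,\theta]$ depend only on $D,N,\theta,\epsilon$. We put $\delta_0=e^{-CD}\delta_1$, and choose $g\ge2C$ last.

\smallskip
\emph{Claim.} Suppose that $\delta_0\le\delta\le\delta_1$, that $(c,(1-C/n)\delta)$ is admissible, and that $c$ has more than $\epsilon n$ zeros. Then one zero can be replaced by a sign so that the new function $c'$ makes $(c',\delta)$ admissible.
\smallskip

Put $H=(W_c+\delta)^{-1}$ and write $H=(\max(W_c,\theta)+\delta)^{-1}+H'$, so that $H'\ge0$. Apply Lemma \ref{local} to the function $1/\max(u,\theta)$. For large $g$, the compressions of the first summand to vertices and to edges with $c(e)=0$ are within $\delta_0+\delta/\theta^2$ of $\Gamma_x$ and $\Gamma_e^0$. Since $(c,\delta)$ is also admissible, $\Tr H'\le C_1\delta n$. By Markov's inequality, some edge $e$ with $c(e)=0$ satisfies
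\[\Tr H'_e\le\frac{3D}{\epsilon n}\Tr H',\qquad\Tr(H^2)_e\le\frac{3D}{\epsilon n}\Tr H^2.\]
In particular $\|H_e-\Gamma_e^0\|\le C_2\delta$.

If $\delta_1$ is small, then $H_e^{-1}+Z^\pm$ is close to $(\Gamma_e^\pm)^{-1}$, and so is positive definite. It is the Schur complement of $W_c+\delta+Z^\pm$ onto $e$. Hence this operator is positive definite too, and the Woodbury formula gives
\[\Tr(W_c+\delta+Z^\pm)^{-1}=\Tr H-\Tr\bigl(T_\pm(H^2)_e\bigr),\quad
T_\pm=H_e^{-1}-H_e^{-1}(H_e^{-1}+Z^\pm)^{-1}H_e^{-1}.\]
If $H_e$ is replaced by $\Gamma_e^0$, then $T_++T_-$ vanishes, because $\Gamma_e^++\Gamma_e^-=2\Gamma_e^0$. Therefore $\|T_++T_-\|\le C_3\delta$. Put $C=3DC_3/\epsilon$. For one of the signs, the trace above is at most
\[\Tr H+\frac{C\delta}{n}\Tr H^2\le\Tr\bigl(W_c+(1-C/n)\delta\bigr)^{-1}.\]
This proves the claim.

Start from $(0,\delta_0)$ and apply the claim until at most $\epsilon n$ zeros remain. There are at most $Dn/2$ steps, so $\delta$ never exceeds $\delta_0(1-C/n)^{-Dn/2}\le\delta_1$. At the end, $Q^c\ge W_c\ge-\delta_1\ge-\theta$.
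\end{proof}

\begin{theorem}\label{signed}
Suppose that $X$ does not have property A, and let $d\ge2$ and $\epsilon>0$. There are disjoint nonempty finite sets $V_n\subset X$, partial injections $\sigma_1,\dots,\sigma_d$ of $V=\bigsqcup_nV_n$, and functions $c_i\colon V\to\{1,-1\}$ with the following properties.
\begin{enumerate}
\item The $\sigma_i$ move points by a bounded distance and preserve each $V_n$. Their girth on $V_n$ tends to infinity.
\item $\sum_i|V_n\cap\dom\sigma_i|\ge(d-\epsilon)|V_n|$ for every $n$.
\item Let $v_i$ be the partial isometry of $\sigma_i$, and write $v_ic_i=\bigoplus_na_{i,n}$. For every $N$ and all contractions $b_1,\dots,b_d\in M_N(\C)$,
\[\limsup_n\Bigl\|\sum_ia_{i,n}\otimes b_i\Bigr\|\le2\sqrt{d-1}.\]
\end{enumerate}
\end{theorem}

\begin{proof}
Enumerate a countable family of $d$-tuples of contractive matrices that is dense in every size. Let $b^{(n)}$ be the direct sum of the first $n$ tuples. Choose small numbers $\theta_n\to0$. Using Lemma \ref{girth} with $\epsilon/2$, choose $V_n$ disjoint from the earlier sets, with girth as large as needed below.

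Consider the graph on $V_n\times\{0,1\}$ with edges from $(x,0)$ to $(\sigma_ix,1)$. It has degrees at most $d$, and its girth is at least that of the $\sigma_i$. Let $Y$ be the self-adjoint operator on this graph whose off-diagonal corner is $\sum_iv_i\otimes b_i^{(n)}$. A forest with degrees at most $d$ has adjacency norm at most $2\sqrt{d-1}$, so $\|\widetilde Y\|\le2\sqrt{d-1}$.

Apply Proposition \ref{signing} to $Q=2\sqrt{d-1}+\theta_n-Y$, allowing $\epsilon|V_n|/2$ zeros. Remove the zero edges from the $\sigma_i$, and use the signs to define the $c_i$. The spectrum of $Y^c$ is symmetric, so $\|\sum_ia_{i,n}\otimes b_i^{(n)}\|\le2\sqrt{d-1}+2\theta_n$. Now (3) follows by density.
\end{proof}

The constant $2\sqrt{d-1}$ is optimal, even for $N=1$: for small $\epsilon$, the bipartite graphs above contain large balls of the $d$-regular tree.

\section{Almost equivariant measures from a finite rank map}\label{s:bap}

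\begin{theorem}\label{bap}
Let $1<p<\infty$. If the inclusion $\Bp(X)\to\B(\ell_p(X))$ is boundedly approximable, then $X$ has property A.
\end{theorem}

The plan resembles Ozawa's extraction of almost invariant states from weak amenability \cite{Oza}. Complete boundedness is not available here. We use instead matrix units that already lie in $\Bp(X)$.

Throughout this section, suppose that the inclusion is approximable with bound $\Lambda\ge1$ and that $X$ does not have property A. Put $\vartheta=\min(1/p,1-1/p)$ and $d=3$. Fix an integer $L\ge8$ with $44\Lambda L^{-\vartheta}\le1/10$. Apply Theorem \ref{signed} with $\epsilon=L^{-2}$, and discard finitely many $V_n$ so that the girth exceeds $2L$.

\subsection{The measures}
For a word $s=i_1\cdots i_k$ in $\{1,\dots,d\}$, put $\sigma_s=\sigma_{i_k}\cdots\sigma_{i_1}$. Let $v_s$ and $v_s^*$ be the operators on $\ell_p(X)$ given by $\sigma_s$ and $\sigma_s^{-1}$. For $|s|\le L$, the domain and the image of $\sigma_s$ each miss at most $|V_n|/L$ points of $V_n$.

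Color $V$ with finitely many colors. We require that the color of $x$ determines all $c_i(x)$, and that distinct points within distance $2L$ in the graph of the $\sigma_i$ have different colors. Declare $z$ and $x$ to be \emph{$j$-equivalent} if, for every composition $\tau$ of at most $j$ of the maps $\sigma_i^{\pm1}$, the points $\tau z$ and $\tau x$ are both undefined or have the same color. There are finitely many classes $[x]_j$. Hence there are only finitely many functions
\[\psi_x=\frac1L\sum_{j=L+1}^{2L}1_{[x]_j},\qquad x\in V.\]
If $z$ and $x$ are $j$-equivalent, then $\sigma_i^{\pm1}z$ and $\sigma_i^{\pm1}x$ are $(j-1)$-equivalent when defined. It follows that
\begin{equation}\label{psi}
\|\psi_{\sigma_ix}\circ\sigma_i-\psi_x\|_\infty\le1/L\qquad(x\in\dom\sigma_i),
\end{equation}
where the composition is extended by zero.

Choose a finite rank map $T\colon\Bp(X)\to\B(\ell_p(X))$ with $\|T\|\le\Lambda$ such that $\|T(a)-a\|\le1/4$ for the finitely many operators $a=v_s\psi_xv_t^*$ with $|s|=|t|<L$. We identify $\ell_\infty(V)^*$ with the space of measures on $\beta V$. For $y\in V$, define
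\[\mu^y_{s,t}(f)=\langle T(v_sfv_t^*)v_t\delta_y,v_s\delta_y\rangle,\qquad
\Phi_k^y=d^{-2k}\sum_{|s|=|t|=k}\mu^y_{s,t}.\]
These measures have norm at most $\Lambda$. Write $(\sigma_w^*\mu)(f)=\mu(v_wfv_w^*)$. Then
\begin{equation}\label{equiv}
\mu^y_{ws,wt}=\sigma_w^*\mu^{\sigma_wy}_{s,t}\qquad(y\in\dom\sigma_w).
\end{equation}

\subsection{Comparison of consecutive levels}
For $1\le k\le L$ and $x\in\dom\sigma_i$, put
\[\omega_k(x,i)=\bigl\|1_{[x]_L}\cdot(\sigma_i^*\Phi_{k-1}^{\sigma_ix}-\Phi_k^x)\bigr\|\le2\Lambda.\]
Put $\omega_k(x,i)=0$ for $x\notin\dom\sigma_i$.

\begin{lemma}\label{levels}
For every $n$, the average of $\sum_{k=1}^L\omega_k(x,i)$ over $x\in V_n$ and $1\le i\le d$ is at most $4\Lambda L^{1-\vartheta}$.
\end{lemma}

\begin{proof}
Fix $y\in V_n$, and let $Z$ be its color class. By the choice of the colors and the girth, the points $\sigma_sz$, for $|s|=L$ and $z\in Z$, are distinct whenever defined. Let $f=[f_{s,t}]$ be a matrix over $\ell_\infty(Z)$ indexed by the words of length $L$. For any signs $\alpha_s,\beta_t$, the operator $\sum\alpha_s\beta_tv_sf_{s,t}v_t^*$ is a direct sum of compressions of signed copies of the matrices $f(z)$. Apply $T$, pair the result with $\sum\beta_tv_t\delta_y\in\ell_p$ and $\sum\alpha_sv_s\delta_y\in\ell_{p'}$, and average over the signs. This gives
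\begin{equation}\label{test}
\Bigl|d^{-L}\sum_{s,t}\mu^y_{s,t}(f_{s,t})\Bigr|\le\Lambda\sup_z\|f(z)\|_{\ell_p\to\ell_p}.
\end{equation}

For $|w|\le L$, let $e_w$ be the $\ell_2$-normalized indicator of the words of length $L$ beginning with $w$. Given functions $\phi_{w,i}$ in the unit ball of $\ell_\infty(Z)$, take
\[f=\sum_{|w|<L}\sum_{i=1}^d\phi_{w,i}\,\bigl(e_{wi}e_{wi}^*-d^{-1}e_we_w^*\bigr).\]
Each $e_we_w^*$ is an averaging operator. So each value of $|w|$ contributes at most $2$ to the norm of $f(z)$ on $\ell_1$ and on $\ell_\infty$. To estimate the norm on $\ell_2$, put $h_{wi}=e_{wi}-d^{-1/2}e_w$. Since $e_w=d^{-1/2}\sum_ie_{wi}$, we have
\[e_{wi}e_{wi}^*-d^{-1}e_we_w^*=h_{wi}e_{wi}^*+d^{-1/2}e_wh_{wi}^*,\qquad
\sum_ih_{wi}h_{wi}^*=\sum_ie_{wi}e_{wi}^*-e_we_w^*.\]
The second identity telescopes to $\sum_{w,i}h_{wi}h_{wi}^*\le1$. Both $\sum_{w,i}e_{wi}e_{wi}^*$ and $\sum_{w,i}d^{-1}e_we_w^*$ are sums of $L$ projections. By the Cauchy--Schwarz inequality, the norm of $f(z)$ on $\ell_2$ is at most $2\sqrt L$. By the Riesz--Thorin theorem, its norm on $\ell_p$ is at most $2L^{1-\vartheta}$.

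Let $\Phi(w)$ be the average of $\mu^y_{ws,wt}$ over $|s|=|t|=L-|w|$. The matrix $\phi e_we_w^*$ contributes $d^{-|w|}\Phi(w)(\phi)$ inside the absolute value in \eqref{test}. Taking the supremum over the $\phi_{w,i}$, we get
\[\sum_{|w|<L}\sum_id^{-|w|-1}\bigl\|1_Z\cdot(\Phi(wi)-\Phi(w))\bigr\|\le2\Lambda L^{1-\vartheta}.\]
If $x=\sigma_wy$ is defined, then $[x]_L\subset\sigma_w(Z)$. By \eqref{equiv}, the norm in this sum is then at least $\omega_{L-|w|}(x,i)$.

Now average over $y\in V_n$. For each $w$, the point $\sigma_wy$ runs once over all but at most $|V_n|/L$ points of $V_n$. The missing points contribute at most $2\Lambda/L$ for each $k$. The required average is therefore at most $2\Lambda L^{1-\vartheta}+2\Lambda$.
\end{proof}

\subsection{A finite-dimensional model}
\begin{proof}[Proof of Theorem \ref{bap}]
Put $\nu_x=\psi_x\cdot L^{-1}\sum_{k=0}^{L-1}\Phi_k^x$, so that $\|\nu_x\|\le\Lambda$. For $x\in\dom\sigma_i$, inequality \eqref{psi} and telescoping give
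\[\|\sigma_i^*\nu_{\sigma_ix}-\nu_x\|\le\frac{3\Lambda}L+\frac1L\sum_{k=1}^L\omega_k(x,i).\]
By Lemma \ref{levels},
\begin{equation}\label{almost}
\sum_i\sum_{x\in V_n\cap\dom\sigma_i}\|\sigma_i^*\nu_{\sigma_ix}-\nu_x\|\le7d\Lambda L^{-\vartheta}|V_n|.
\end{equation}
We have $\psi_x(x)=1$. By the choice of $T$, the number $\Phi_k^x(\psi_x)$ is within $1/4$ of the proportion of pairs $(s,t)$ for which $\sigma_sx$ and $\sigma_tx$ are both defined. On average over $V_n$, this proportion is at least $1-2/L\ge3/4$. Hence
\begin{equation}\label{mass}
\sum_{x\in V_n}\|\nu_x\|\ge|V_n|/2.
\end{equation}

Since $T$ has finite rank, and only finitely many words and functions $\psi_x$ occur, the $\nu_x$ span a finite-dimensional space. Extend each $\sigma_i$ to a homeomorphism between clopen subsets of $\beta V$. Choose a finite positive measure $m$ on $\beta V$ which is quasi-invariant under the $\sigma_i$ and dominates all the $\nu_x$. Let $\kappa_i$ be the partial isometry of $L^2(m)$ induced by $\sigma_i$, with the square root of the Radon--Nikodym derivative included. Put
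\[b_i=\kappa_ic_i,\qquad\xi_x=(d|\nu_x|/dm)^{1/2},\qquad\xi^{(n)}=\sum_{x\in V_n}\delta_x\otimes\xi_x.\]
Since $\|\xi_x-\xi_y\|^2\le\|\nu_x-\nu_y\|$, the set of all $\xi_x$ is relatively compact in $L^2(m)$.

The measure $\nu_x$ is carried by the closure of $[x]_L$, so $c_i\xi_x=c_i(x)\xi_x$. The two signs in $a_{i,n}\otimes b_i$ therefore cancel. Using $\sqrt{uv}\ge u-|u-v|$, we obtain
\[\langle(a_{i,n}\otimes b_i)\xi^{(n)},\xi^{(n)}\rangle
=\sum_x\langle\kappa_i\xi_x,\xi_{\sigma_ix}\rangle
\ge\sum_x\bigl(\|\nu_x\|-\|\sigma_i^*\nu_{\sigma_ix}-\nu_x\|\bigr),\]
where $x$ runs over $V_n\cap\dom\sigma_i$. Sum over $i$, and use \eqref{almost}, \eqref{mass} and Theorem \ref{signed}(2). The result is at least
\[3\|\xi^{(n)}\|^2-22\Lambda L^{-\vartheta}|V_n|\ge(3-44\Lambda L^{-\vartheta})\|\xi^{(n)}\|^2\ge2.9\,\|\xi^{(n)}\|^2.\]
By compactness and \eqref{mass}, there is a finite rank projection $q$ on $L^2(m)$ such that $\|(1\otimes q)\xi^{(n)}-\xi^{(n)}\|\le\|\xi^{(n)}\|/200$ for all $n$. Then $\|\sum_ia_{i,n}\otimes qb_iq\|\ge2.87>2\sqrt2$ for all $n$. This contradicts Theorem \ref{signed}(3).
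\end{proof}

\section{Uniform Roe algebra of a sequence of random graphs}\label{s:random}

Fix $D\ge3$. In this section, we show that all ghosts on suitable $D$-regular graphs come from the averaging projection.

\subsection{An entropy inequality}
For a graph $G=(V,E)$ and a positive definite operator $\Sigma$ on $\ell_2(V)\otimes\C^N$, define the Bethe entropy
\[h(\Sigma)=\sum_{x\in V}\log\det\Sigma_x+\sum_{e=xy\in E}\bigl(\log\det\Sigma_e-\log\det\Sigma_x-\log\det\Sigma_y\bigr).\]
It depends only on the compressions to vertices and edges, so it also makes sense for the family $\Gamma=(\Gamma_x,\Gamma_e)$ of Subsection \ref{s:cover}. The following first moment estimate is in the spirit of Bowen \cite{Bowen}, Backhausz and Szegedy \cite{BS}, and Austin \cite{Austin}. What matters here is that it holds for all $\Sigma$ at once.

\begin{proposition}\label{entropy}
For all $N$, $\kappa\ge1$ and $\epsilon>0$, there is $\eta>0$ such that a uniformly random $D$-regular graph on $n$ vertices has the following property, with probability tending to $1$. If $\Sigma\ge\kappa^{-1}$, $\max_x\|\Sigma_x\|\le\kappa$ and $\Tr\Sigma^2\le\eta n^2$, then $\log\det\Sigma\le h(\Sigma)+\epsilon n$.
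\end{proposition}

\begin{proof}
Conjugating $\Sigma$ by $\bigoplus_x\Sigma_x^{-1/2}$ does not change $\log\det\Sigma-h(\Sigma)$. So we may instead assume that $\Sigma_x=1$, $\Sigma\ge\kappa^{-2}$ and $\Tr\Sigma^2\le\kappa^2\eta n^2$. The off-diagonal blocks then lie in the compact set $\mathcal C=\{C:\|C\|\le1-\kappa^{-2}\}$. Also $h(\Sigma)=-\sum_{xy\in E}J(\Sigma_{xy})$, where $J(C)=-\log\det(1-C^*C)$.

Let $\gamma_C$ be the centered complex Gaussian density on $\C^N\times\C^N$ with covariance $\left(\begin{smallmatrix}1&C\\C^*&1\end{smallmatrix}\right)$. Write $\E_C$ for expectation under independent samples from this law. The function $l_C=\log(\gamma_C/\gamma_0)$ satisfies $\E_Cl_C=J(C)$. Choose a finite set $\mathcal C_0\subset\mathcal C$ such that for each $C'\in\mathcal C$, some $C\in\mathcal C_0$ satisfies $\E_{C'}l_C\ge J(C')-\epsilon/D$.

Let $k$ be a large integer, fixed at the end. For $u,v\in(\C^N)^k$, put
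\[F_C(u,v)=\min\Bigl\{\exp\sum_{j=1}^kl_C(u_j,v_j),\ M\Bigr\}.\]
Take $M$ so large that $\E_{C'}\log F_C\ge k\E_{C'}l_C-1$ for all $C\in\mathcal C_0$ and $C'\in\mathcal C$. We have $\E_0F_C\le1$. By continuity at $C'=0$ and the bound $F_C\le M$, there is $M'$ with $\E_{C'}F_C\le2+M'\|C'\|^2$ for all contractions $C'$. Put $\eta=1/(M'\kappa^2)$.

Suppose that a graph on $\{1,\dots,n\}$ violates the conclusion for some $\Sigma$. List its edges lexicographically as $(x_j,y_j)$, with $x_j<y_j$. Let $C_j\in\mathcal C_0$ correspond to $\Sigma_{x_jy_j}$. There are at most $(D+1)^n|\mathcal C_0|^{Dn/2}$ possible lists $\tau=(x_j,C_j)_j$. Each list defines a probability distribution on the sequences $y=(y_j)$ in $\{1,\dots,n\}$, by
\[\pi_\tau(y)=\int\prod_j\frac{F_{C_j}(w_{x_j},w_{y_j})}{\sum_zF_{C_j}(w_{x_j},w_z)}\,d\gamma(w).\]
Here $\gamma$ is the standard Gaussian measure on $((\C^N)^k)^n$.

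Change the measure to the law of $k$ independent Gaussian vectors with covariance $\Sigma$. Its relative entropy with respect to $\gamma$ is $-k\log\det\Sigma$. Under this law, the expected logarithm of the $j$th numerator is at least $k(J(\Sigma_{x_jy_j})-\epsilon/D)-1$. That of the denominator is at most
\[\log\Bigl(2n+M'\sum_z\|\Sigma_{x_jz}\|^2\Bigr)\le\log n+1+\frac{M'}n\sum_z\|\Sigma_{x_jz}\|^2.\]
The last terms add up to at most $Dn$. Jensen's inequality now gives
\[\log\pi_\tau(y)\ge k\bigl(\log\det\Sigma-h(\Sigma)-\epsilon n/2\bigr)-\tfrac{Dn}2\log n-2Dn.\]
So each $\tau$ accounts for at most $n^{Dn/2}e^{2Dn-k\epsilon n/2}$ violating graphs. For $Dn$ even, the number of all $D$-regular graphs is $n^{Dn/2}e^{O(n)}$ \cite{Bol}. If $k$ is large in terms of $D$, $\epsilon$ and $|\mathcal C_0|$, the violating proportion is at most $e^{-n}$ for large $n$.
\end{proof}

We also need the case of equality on the cover; compare \cite{BBGSS}.

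\begin{lemma}\label{equality}
In the setting of Subsection \ref{s:cover}, $h(\Gamma)=-\tau(\log\widetilde Q)$. Here $\tau(a)=\sum_{x\in V}\Tr a_{\tilde x}$ is the trace on operators invariant under deck transformations, and $\tilde x$ is a lift of $x$.
\end{lemma}

\begin{proof}
Replace $Q$ by $Q_s=1-s+sQ$, for $0\le s\le1$. Both sides vanish at $s=0$. By \eqref{bethe}, the gradient of $h$ at the corresponding family $\Gamma$ is $Q_s$. So both sides have derivative $\tau(\widetilde Q_s\frac d{ds}\widetilde Q_s^{-1})$.
\end{proof}

\subsection{Choice of the graphs}
We use three facts about uniformly random $D$-regular graphs on $n$ vertices. For each $g$, the probability that the girth is at least $g$ has a positive limit \cite{Bol}. With probability tending to $1$, the Cheeger constant exceeds a positive constant depending on $D$ \cite{HLW}. For each $\beta>0$ there is $\delta>0$ such that, with probability tending to $1$, every set $Y$ of at most $\delta n$ vertices spans at most $(1+\beta)|Y|$ edges \cite[Theorem 4.16]{HLW}.

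By a diagonal choice, we obtain expanders $G_n$, with vertex sets $V_n$ and girth tending to infinity, such that each instance of the last fact and of Proposition \ref{entropy} holds for all large $n$. Let $X=\bigsqcup_nV_n$, with distinct graphs at infinite distance, and let $\A=\CstarU(X)\subset\prod_n\B(\ell_2(V_n))$. The spectral gap shows that $\A$ contains the \emph{averaging projection} $P$ onto the functions constant on each $V_n$. It is a non-compact ghost, so $X$ does not have property A \cite{RW}.

For $a\in M_N(E_R)$ and large $n$, the block $a_n$ lifts to an operator $\widetilde a_n$ of propagation at most $R$ on the $D$-regular tree. The tree has property A, so these norms can be computed, uniformly in $n$, on large balls (see the maps in the first paragraph of Section \ref{s:main}). As in \cite{WY}, lifting therefore extends to a $*$-homomorphism $\lambda$ on $\A$, with values in the bounded sequences of operators on the tree modulo null sequences. For $a\in M_N(\A)$ it satisfies
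\begin{equation}\label{lambda}
\|\lambda(a)\|=\sup_S\limsup_n\max_{y\in V_n}\|P_{N(y;S)}a_nP_{N(y;S)}\|.
\end{equation}
This formula shows that $I=\ker\lambda$ is the ideal of ghosts.

\begin{lemma}\label{small}
For $a\in M_N(\A)$ and $\epsilon>0$, there is $\delta>0$ such that $\|a_nP_Y\|\le\|\lambda(a)\|+\epsilon$ for all large $n$ and all $Y\subset V_n$ with $|Y|\le\delta|V_n|$.
\end{lemma}

\begin{proof}
We may assume that $a\in M_N(E_R)$. Fix a small $\beta>0$. If $\delta$ is small and $n$ is large, then every subset $Y''$ of the $R$-neighborhood $Y'$ of $Y$ spans at most $(1+\beta)|Y''|$ edges, and the girth exceeds $1/\beta$ and $2R+1$. A connected subgraph of $Y'$ which has $m$ vertices and contains a cycle then has cycle rank at most $\beta m+1\le2\beta m$. Hence the cycle rank of any subgraph of $Y'$ is at most $2\beta$ times its number of edges.

Let $\xi$ be a unit vector supported in $Y$. Give an edge $e$ in $Y'$ the weight $\sum\{\|\xi_x\|^2:e\subset N(x;R)\}$. The total weight is at most $D^{R+1}$. Choose a spanning forest $F$ of $Y'$ by the greedy algorithm, taking heavier edges first. For each $t$, the number of edges of weight greater than $t$ outside $F$ is the cycle rank of the graph of all edges of weight greater than $t$. Integrating in $t$, we see that the weight outside $F$ is at most $2\beta D^{R+1}$.

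Restrict $\xi$ to the points $x$ for which all edges in $N(x;R)$ belong to $F$. The resulting vector $\xi'$ satisfies $\|\xi-\xi'\|^2\le2\beta D^{R+1}$. Lifting each component of $F$ to the tree, we get $\|a_n\xi'\|\le\|\widetilde a_n\|$. Since $\beta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Eigenvalues outside the spectrum of the cover}
\begin{proposition}\label{outliers}
Let $Q\in M_N(E_1)$ be self-adjoint, with $0<\theta\le\widetilde Q_n\le\theta^{-1}$ for all large $n$. Then the number $m_n$ of eigenvalues of $Q_n$ below $-\theta$, counted with multiplicity, is bounded.
\end{proposition}

\begin{proof}
Suppose that $m_n\to\infty$ along a subsequence. We omit the index $n$. Let $\Phi^0$ be $|V|/m$ times the spectral projection for these eigenvalues, and put $\rho_x=\Tr\Phi^0_x$. Then
\[\sum_x\rho_x=|V|,\qquad\Tr(Q\Phi^0)\le-\theta|V|,\qquad\Tr(\Phi^0)^2=|V|^2/m.\]

We first remove the points where $\rho$ is large. Lemma \ref{small}, applied to $\theta^{-1}-Q$, gives $\delta>0$ such that $P_YQP_Y\ge0$ whenever $|Y|\le\delta|V|$. Put $r=4D/\theta^2$, and let $Y=\{x:\rho_x>e^s/\delta\}$ for some $s\in[0,r]$. Then $|Y|\le\delta|V|$. An edge $xy$ leaves $Y$ for a set of parameters $s$ of length at most $|\log(\rho_x/\rho_y)|$, and
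\[\sqrt{\rho_x\rho_y}\,|\log(\rho_x/\rho_y)|\le\rho_x+\rho_y.\]
So we can choose $s$ for which the sum of $\sqrt{\rho_x\rho_y}$ over the edges leaving $Y$ is at most $D|V|/r$. Since $|\Tr(Q_{xy}\Phi^0_{yx})|\le\theta^{-1}\sqrt{\rho_x\rho_y}$, the operator $\Phi=P_{V\setminus Y}\Phi^0P_{V\setminus Y}\ge0$ satisfies
\[\Tr(Q\Phi)\le-\theta|V|/2,\qquad\|\Phi_x\|\le e^r/\delta,\qquad\Tr\Phi^2=o(|V|^2).\]

Fix $0<t\le1$, and put $\Sigma^0=\max(Q,\theta)^{-1}$ and $\Sigma=\Sigma^0+t\Phi$. Lemmas \ref{local} and \ref{equality} give $\log\det\Sigma^0=h(\Gamma)+o(|V|)$. Proposition \ref{entropy} applies to $\Sigma$ for every $\epsilon$, so
\[h(\Gamma)+o(|V|)=\log\det\Sigma^0\le\log\det\Sigma\le h(\Sigma)+o(|V|).\]
On the other hand, the compressions of $\Sigma^0$ to vertices and edges converge uniformly to those of $\Gamma$. By \eqref{bethe}, the gradient of $h$ at $\Gamma$ is $Q$. Taylor's formula gives
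\[h(\Sigma)\le h(\Gamma)+t\Tr(Q\Phi)+Ct^2|V|+o(|V|),\]
with $C$ independent of $t$ and $n$. For $t<\theta/2C$, these inequalities are contradictory.
\end{proof}

\begin{theorem}\label{ghost}
The ideal $I$ is generated by $P$, and is of type I.
\end{theorem}

\begin{proof}
Let $\mathcal F\subset\prod_n\B(\ell_2(V_n))$ be the closure of the ideal of sequences of uniformly bounded rank, and let $q$ be the quotient map. Let $a\in M_N(E_1)$ be self-adjoint with $\|\lambda(a)\|\le1$. Proposition \ref{outliers}, applied to $1+2\theta\pm a$ for all small $\theta$, gives $\|q(a)\|\le1$. Thus $\lambda(a)\mapsto q(a)$ is a well-defined unital complete contraction on the operator system $\lambda(E_1)$.

We use Pisier's linearization argument \cite{Pisier}. The space $E_1$ contains unitaries that generate $\A$, namely the diagonal unitaries and the involutions given by a proper edge coloring. Extend the map to $\lambda(\A)$ by Arveson's theorem. The images of these unitaries under $\lambda$ lie in its multiplicative domain. So $q|_\A$ factors through $\lambda$, and $I\subset\mathcal F$.

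Let $a\in I$ be positive and $\epsilon>0$. The number of eigenvalues of $a_n$ above $\epsilon$ is bounded. A unit eigenvector $\xi$ for such an eigenvalue satisfies $\|P_Y\xi\|\le\|a_nP_Y\|/\epsilon$. Take $Y=\{x:|\xi_x|^2>1/(\delta|V_n|)\}$, which has at most $\delta|V_n|$ points. By Lemma \ref{small}, for small $\delta$ and all large $n$, the vector $\xi$ is as close as we wish to a vector $|V_n|^{-1/2}f$ with $\|f\|_\infty\le\delta^{-1/2}$. For the remaining finitely many $n$, it is exactly of this form with some larger bound. Hence $a$ is a norm limit of finite sums $\sum_jf_jPf_j^*$ with $f_j\in\ell_\infty(X)$.

So $P$ generates $I$. Since $P\A P$ is commutative, $I$ is Morita equivalent to a commutative algebra, and is of type I.
\end{proof}

\section{Main theorems}\label{s:main}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (\ref{m:A}). We recall the proof of (\ref{m:MAP}); see \cite{Chung}. Take $\zeta_x$ as in the definition of property A, and put $\phi_z(x)=\zeta_x(z)$. Compression is a contraction from $\Bp(X)$ to $\prod_z\B(\ell_p(N(z;S)))$. This product has the metric approximation property, because the balls have bounded size. By H\"older's inequality, $(a_z)\mapsto\sum_z\phi_z^{1/p'}a_z\phi_z^{1/p}$ is a contraction back to $\Bp(X)$. If $\dist(x,y)\le R$, the composition multiplies the $(x,y)$ entry by a number in $[1-\epsilon,1]$. So these compositions converge pointwise to the identity, and (\ref{m:MAP}) holds.

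The implications (\ref{m:MAP})$\Rightarrow$(\ref{m:BAP})$\Rightarrow$(\ref{m:incl}) are immediate, and (\ref{m:incl})$\Rightarrow$(\ref{m:A}) is Theorem \ref{bap}.

Property A makes $\A$ nuclear, which implies (\ref{m:seq}), (\ref{m:norm}) and (\ref{m:LLP}). Assume (\ref{m:LLP}), and write $\A$ as a quotient of the full C$^*$-algebra of a free group. A local lift of the identity is a complete isometry, and its range lies in a copy of $\mathrm C^*(F_\infty)$. This gives (\ref{m:sep}).

It remains to show that (\ref{m:seq}), (\ref{m:norm}) and (\ref{m:sep}) fail if $X$ does not have property A. We follow the method of Junge and Pisier \cite{JP}. Take $d$ large and apply Theorem \ref{signed} with $\epsilon=1$. Put $\gamma=2\sqrt{d-1}+1<d-1$. After passing to a subsequence, we have
\begin{equation}\label{code}
\Bigl\|\sum_ia_{i,n}\otimes a_{i,m}\Bigr\|\le\gamma\quad(m\ne n),\qquad
\Bigl\|\sum_ia_{i,n}\otimes a_{i,n}\Bigr\|\ge d-1.
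\end{equation}
The second inequality is seen on the vector $\sum_x\delta_x\otimes\delta_x$. We may also assume that the joint $*$-moments of $(a_{i,n})_i$, for the normalized traces, converge. For $\Omega\subset\N$, put $a_i^\Omega=\bigoplus_{n\in\Omega}a_{i,n}\in\A$.

\emph{Failure of (\ref{m:seq}).} Let $x=\sum_ia_i^\N\otimes a_i^\N$. Compression by $P_{V_n}\otimes1$, as $n\to\infty$, shows that the distance from $x$ to $K\otimes_{\min}\A$ is at least $d-1$. The norm of its image in $(\A/K)\otimes_{\min}\A$ is at most $\sup_m\sup_{n>m}\|\sum_ia_{i,n}\otimes a_{i,m}\|\le\gamma$.

\emph{Failure of (\ref{m:norm}).} Let $\Omega$ and $\Omega'$ be the even and the odd numbers, and let $x=\sum_ia_i^\Omega\otimes a_i^{\Omega'}$. Then $\|x\|_{\min}\le\gamma$. Let $(M,\tau)$ be the tracial von Neumann algebra generated by a tuple $(z_i)$ with the limit moments. Compress to the even blocks, pass to a tracial ultraproduct, and apply the conditional expectation onto $M$. This gives a unital completely positive map $\A\to M$ with $a_i^\Omega\mapsto z_i$.

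Transposition is an isomorphism $\A\to\A^{\mathrm{op}}$, and the $a_{i,n}$ are real. So the odd blocks give a unital completely positive map $\A\to M^{\mathrm{op}}$ with $a_i^{\Omega'}\mapsto(z_i^*)^{\mathrm{op}}$. The functional $u\otimes v^{\mathrm{op}}\mapsto\tau(uv)$ is a state on $M\otimes_{\max}M^{\mathrm{op}}$. Hence $\|x\|_{\max}\ge\sum_i\tau(z_iz_i^*)\ge d-1$.

\emph{Failure of (\ref{m:sep}).} Suppose that (\ref{m:sep}) holds with distortion $\Lambda$, and take $d$ with $d-1>\Lambda\gamma+1$. For each $\Omega$, choose an embedding $\phi_\Omega$ of the span of the $a_i^\Omega$ into the separable space, with $\|\phi_\Omega\|_{\mathrm{cb}}\le\Lambda$ and $\|\phi_\Omega^{-1}\|_{\mathrm{cb}}\le1$. There are uncountably many $\Omega$, so two distinct sets satisfy $\sum_i\|\phi_\Omega(a_i^\Omega)-\phi_{\Omega'}(a_i^{\Omega'})\|\le1$. We may assume that there is $n\in\Omega\setminus\Omega'$. Then \eqref{code} gives the contradiction
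\[d-1\le\Bigl\|\sum_i\phi_\Omega(a_i^\Omega)\otimes a_{i,n}\Bigr\|\le\Lambda\Bigl\|\sum_ia_i^{\Omega'}\otimes a_{i,n}\Bigr\|+1\le\Lambda\gamma+1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Take $X$, $\A$, $\lambda$ and $I$ from Section \ref{s:random}. Assertion (1) is Theorem \ref{ghost}. In particular, $I$ is nuclear.

On a tree, the kernel $e^{-t\dist}$ is positive definite \cite{Haa}, and the indicator of $\{\dist=k\}$ has Schur multiplier norm at most $2k$ for $k\ge1$ \cite[Chapter 12]{BO}. By truncation, we obtain finitely supported functions $m_j$, with $m_j(0)=1$ and $m_j\to1$ pointwise, such that $m_j(\dist)$ has Schur multiplier norm at most $1+1/j$ on the tree.

Let $\Theta_j$ be Schur multiplication by $m_j(\dist)$ on $\B(\ell_2(X))$. It is a unital completely bounded map into some $E_R$. Balls of a fixed radius in $G_n$ are eventually isometric to balls in the tree, so \eqref{lambda} gives $\|\lambda\circ\Theta_j\|_{\mathrm{cb}}\le1+1/j$. Moreover $\lambda(\Theta_j(a))\to\lambda(a)$ when $a$ has finite propagation, and hence for all $a\in\A$.

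For (2), write $\A^{**}=I^{**}\oplus\lambda(\A)^{**}$. Since $I^{**}$ is injective, the map $\A\to I^{**}$ has a unital completely positive extension to $\B(\ell_2(X))$. A point-weak$^*$ cluster point of $(\lambda\circ\Theta_j)_j$ is a unital complete contraction into $\lambda(\A)^{**}$ extending $\lambda$. The direct sum of these two maps is a weak expectation.

For (3), we use the kind of extension argument found in \cite{Kir}. Let $x\in\A\otimes_{\min}\K$ and $\epsilon>0$. For large $j$, the element $y=x-(\Theta_j\otimes\id)x$ satisfies $\|(\lambda\otimes\id)y\|<\epsilon$. The kernel of $\lambda\otimes\id$ is $I\otimes_{\min}\K$. So some $u$ in an approximate unit of $I$ satisfies $\|((1-u)\otimes1)y\|<\epsilon$. The map
\[a\longmapsto\Theta_j(a)+u\,(a-\Theta_j(a)),\]
tensored with the identity, therefore moves $x$ by less than $\epsilon$. Its two summands are completely bounded maps into $E_R$ and $I$. The space $E_R$ is completely isomorphic to $\ell_\infty$, and $I$ is nuclear, so both have the operator approximation property. Composing the summands with suitable finite rank maps on $E_R$ and $I$ completes the proof.
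\end{proof}

\begin{remark}
Infinite distances are not essential in Theorem \ref{example}. For the coarse disjoint union with finite distances, the uniform Roe algebra is $\A+\K(\ell_2(X))$. The same proof applies with the type I ideal $I+\K(\ell_2(X))$, which is again generated by $P$.
\end{remark}

\end{document}
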